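# $L^q$ dimensions of Furstenberg measure for $\mathrm{SL}(2,\mathbb R)$ random matrix products, without separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the $L^q$ spectrum of the Furstenberg measure of a compactly supported, strongly irreducible and proximal measure $\mu$ on $\mathrm{SL}(2,\mathbb R)$, with no Diophantine or uniform hyperbolicity assumption. The formula holds for all $q>1$ when $\mu$ is symmetric or of Schrödinger type, and on an interval $(1,q_0)$ for every $\mu$. It implies that at every small coupling the density of states of the Anderson–Bernoulli model is Hölder continuous of every exponent below one, away from the band centre and edges.

## 1 Introduction

Let $\mu$ be a compactly supported probability measure on $G=\mathrm{SL}(2,\mathbb R)$. We always assume that $\mu$ is *strongly irreducible and proximal* (SIP): the semigroup generated by its support preserves no finite subset of $\mathbb P=\mathbb{RP}^1$ and contains a hyperbolic matrix. There is then a unique $\mu$-stationary probability measure $\nu$ on $\mathbb P$, the *Furstenberg measure*. Its *Frostman dimension* is
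$$\dim_F\nu=\sup\Big\{s\ge0:\ \sup_{x,r}r^{-s}\nu(B(x,r))<\infty\Big\}.$$
Identify $\mathbb P$ with $\mathbb R/\mathbb Z$ and let $\mathcal D_m$ be its partition into dyadic intervals of length $2^{-m}$. For $q>1$ the *$L^q$ spectrum* of $\nu$ is
$$\tau(q)=\lim_{m\to\infty}-\frac1m\log_2\sum_{I\in\mathcal D_m}\nu(I)^q,$$
and $\tau(q)/(q-1)$ is its *$L^q$ dimension*. We will see that the limit exists. Writing $\mu^n$ for convolution powers and $|g|$ for the operator norm, put
$$T(q)=\sup\Big\{s\ge0:\ \sup_n\sum_{g\in G}\mu^n(\{g\})^q\,|g|^{2s}<\infty\Big\}\in[0,\infty].$$
There are three elementary upper bounds for $\tau(q)$:

1. $q-1$, because $\mathbb P$ is one-dimensional;
2. $T(q)$, because each atom of $\mu^n$ puts a contracted copy of $\nu$ inside $\nu$;
3. $q\dim_F\nu$, which comes from the heaviest interval.

The question studied here is whether anything else can lower $\tau(q)$. The chief suspects are products which are extremely close without being equal.

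#### Motivation 1: Dimension theory of Furstenberg measure

Guivarc'h [Gui90] proved that $\dim_F\nu>0$. Rush [Rus26] found a formula for $\dim_F\nu$ under SIP alone, and proposed the $L^q$ dimensions as the next problem. Hochman and Solomyak [HS17], building on [Hoc14], computed the Hausdorff dimension of $\nu$ for finitely supported *Diophantine* $\mu$, meaning that distinct products of length $n$ are $c^n$-separated. They also asked whether $\nu$ has dimension one whenever $\mu$ has no atoms.

For self-similar measures, Shmerkin [Shm19] computed the $L^q$ dimensions under exponential separation. Usuki [Usu25] extended this to finite, uniformly hyperbolic, Diophantine subsets of $G$ generating a free semigroup, and discovered that the third bound can be the smallest. Harmonic measures of hyperbolic groups were analysed by Tanaka [Tan17].

The separation hypothesis was recently removed from the formula for the Hausdorff dimension of self-similar measures on the line [KK26, Ope26]. That formula describes typical points, whereas $\tau(q)$ is carried by exponentially rare trajectories, whose increments need not be independent.

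#### Motivation 2: The Anderson–Bernoulli model

Consider the operator $(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda v_n\psi_n$ on $\ell^2(\mathbb Z)$, where the $v_n=\pm1$ are independent fair signs. Its integrated density of states is Hölder continuous, and Halperin showed that the exponent can be small when $\lambda$ is large (see [ST85]).

For small $\lambda$ and energies away from $0,\pm2$, Bourgain [Bou12] obtained an exponent tending to $1$ as $\lambda\to0$, and Hart and Virág [HV17] obtained $1-O(\lambda)$. Bourgain [Bou14] also proved higher smoothness for certain algebraic $\lambda$. To treat every $\lambda$ and every energy, one needs a dimension theory with no arithmetic hypothesis.

### 1.1 Main results

Let $\check\mu$ be the image of $\mu$ under $g\mapsto g^{-1}$. It is SIP, and we write $\check\nu$ for its Furstenberg measure.

**Theorem 1.1.** *For every compactly supported SIP measure $\mu$ and every $q>1$,*
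$$\min\{q-1,\ T(q),\ q\dim_F\nu,\ q\dim_F\check\nu\}\ \le\ \tau(q)\ \le\ \min\{q-1,\ T(q),\ q\dim_F\nu\}.$$
*In particular, if $\dim_F\nu\le\dim_F\check\nu$, then*
$$\tau(q)=\min\{q-1,\ T(q),\ q\dim_F\nu\}\qquad\text{for all }q>1.\tag{1.1}$$

The condition for (1.1) always holds for at least one of $\mu$ and $\check\mu$. It holds for both if they are conjugate in $\mathrm{GL}(2,\mathbb R)$. This covers symmetric measures, measures invariant under transposition, and Schrödinger cocycles with bounded i.i.d. potential. In these cases Theorem 1.1 and [Rus26] together determine all $L^q$ dimensions with $1<q\le\infty$. Since both Frostman dimensions are positive, we also obtain a statement for every $\mu$.

**Corollary 1.2.** *Let $q_0=(1-\min\{\dim_F\nu,\dim_F\check\nu\})^{-1}\in(1,\infty]$. Then $\tau(q)=\min\{q-1,T(q)\}$ for $1<q<q_0$. If $\mu$ has no atoms, then $\tau(q)=q-1$ for these $q$, and so $\nu$ has Hausdorff dimension one.*

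The last statement answers the question of Hochman and Solomyak. If $\mu=\sum p_i\delta_{A_i}$ and the $A_i$ generate a free semigroup, as Lebesgue-almost every tuple does, then $T(q)$ is the zero of the pressure
$$s\mapsto\lim_n\frac1n\log\sum_{|w|=n}p_w^q|A_w|^{2s}.$$

We do not determine $\tau(q)$ when $q\dim_F\check\nu$ is strictly the smallest of the four terms. In that regime the dominant trajectories may behave like an affine iterated function system, for which $\check\nu$ would be a point mass.

The spectrum $\tau$ governs the local dimensions of $\nu$, as it does for self-conformal measures [Fen07].

**Theorem 1.3.** *If $\tau$ is differentiable at $q>1$, then*
$$\dim_H\Big\{x:\ \lim_{r\to0}\frac{\log\nu(B(x,r))}{\log r}=\tau'(q)\Big\}=q\tau'(q)-\tau(q).$$

The case $q=2$ of Theorem 1.1 has the following application.

**Theorem 1.4.** *For every $\delta>0$ there is $\lambda_0>0$ with the following property. For every $0<\lambda<\lambda_0$, the Lyapunov exponent and the integrated density of states of the Anderson–Bernoulli model are Hölder continuous of every exponent less than one on $\{\delta\le|E|\le2-\delta\}$.*

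### 1.2 Sketch of the proof

Suppose that $\tau(q)$ is smaller than all four terms. In Section 2 we stop the walk when it first magnifies a given interval to unit size. This replaces uniform hyperbolicity. In Section 3 we show that the stopped measures which dominate the $L^q$ sum are concentrated on few, exponentially small balls of $G$. That section follows the flattening method of [Shm19] and the linearisation used in [HS17, Usu25]. A Diophantine condition would finish the proof at this point.

Section 4 is the replacement for that condition. Cut a long product into blocks, and compare it with a second product in which the odd blocks are resampled and the even blocks are shared. The discrepancy between the partial products is a function of the earlier blocks. If the full products nearly agree, it is also, to high accuracy, a function of the later blocks. A shared block $h$ acts on the discrepancy by conjugation. This forces either the attracting direction of $h$ to be predictable from the past, or its repelling direction to be predictable from the future. Both events are exponentially unlikely, however small the discrepancy is.

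In Section 5 we apply flattening at every scale to reduce to independent blocks, and then prove the theorems. Appendix A contains two weak-disorder estimates needed for Theorem 1.4.

## 2 Preliminaries

### 2.1 Notation and expansion bounds

Logarithms are to base $2$. We fix $q>1$ and write $\tau=\tau(q)$, $\alpha=\dim_F\nu$, $\check\alpha=\dim_F\check\nu$. Constants $C,c>0$ depend only on $\mu$ and $q$, except in Section 3, where they may also depend on the auxiliary parameters. Let $M=\max_{g\in\operatorname{supp}\mu}|g|^2$. Balls in $G$ refer to a left-invariant Riemannian metric $d_G$.

For an interval $I$, the concentric interval $a$ times as long is $aI$; it is all of $\mathbb P$ if its length exceeds $1$. For a measure $\theta$ on $G$, its mass is $|\theta|$, and $\theta\nu=\int g\nu\,d\theta(g)$.

Write $|gx|=|gu|$, where $u$ is a unit vector in $x\in\mathbb P$. Then $g'(x)=|gx|^{-2}$. Let $\omega_-(g)$ be the direction most contracted by $g$, and put $\upsilon_+(g)=\omega_-(g^{-1})$. We have
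$$\sin\pi d(gx,gy)=\frac{\sin\pi d(x,y)}{|gx||gy|},\qquad|gx|\ge2|g|\,d(x,\omega_-(g)).\tag{2.1}$$

For a matrix $X$, let $Q_X(v)=v\wedge Xv$. The norm of this quadratic form is comparable to that of the traceless part of $X$, and $Q_{h^{-1}Xh}=Q_X\circ h$ for $h\in G$. Factoring a quadratic form $Q\ne0$ over $\mathbb C$ shows that
$$\{x\in\mathbb P:|Q(x)|\le r^2\|Q\|\}\ \text{ is covered by }O(1)\text{ intervals of length }r.\tag{2.2}$$

Let $X_1,X_2,\dots$ be independent with law $\mu$, and $Z_t=X_1\cdots X_t$. We use the following classical facts [BL85, BQ16, Gui90].

- The dimensions $\alpha$ and $\check\alpha$ are positive. In particular $\nu$ and $\check\nu$ have no atoms.
- Almost surely $Z_t\nu\to\delta_\xi$, where $\xi$ has law $\nu$. Given the walk up to a finite stopping time $t$, the law of $\xi$ is $Z_t\nu$.
- $\mathbf P(|Z_t|\le2^{ct})\le C2^{-ct}$.

Fix $r_0\in(0,1/4)$ such that balls of radius $r_0$ have measure at most $1/2$ for both $\nu$ and $\check\nu$. Put $C_0=1/(4r_0)$.

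**Lemma 2.1.** *For all $g\in G$ and $x\in\mathbb P$, we have $g\nu(B(x,C_0|g^{-1}x|^2))\ge1/2$. The same holds for $\check\nu$.*

*Proof.* Let $y_0=g^{-1}x$, so that $|gy_0|=|g^{-1}x|^{-1}$. If $d(y,\omega_-(g))\ge r_0$, then $|gy|\ge2r_0|gy_0|$. By (2.1), $d(gy,x)\le C_0|gy_0|^{-2}$. ∎

Let $U^r$ denote the $r$-neighbourhood of a set $U$. Stationarity and Lemma 2.1 give, for every $t$,
$$\begin{aligned}\mu^t\{g:|g^{-1}x|^2\le r\text{ for some }x\in U\}&\le2\nu(U^{C_0r}),\\ \mu^t\{g:|gx|^2\le r\text{ for some }x\in U\}&\le2\check\nu(U^{C_0r}).\end{aligned}\tag{2.3}$$

For a measure $\eta$ on $\mathbb P$, put $\|\eta\|_m=(\sum_{I\in\mathcal D_m}\eta(I)^q)^{1/q}$, and let $S_m=\|\nu\|_m^q$. If intervals $J_i$ have length $O(2^{-m})$ and bounded overlap, then $\sum\eta(J_i)^q\le C\|\eta\|_m^q$. Consequently,
$$(g^{-1})'\le C2^{k-m}\text{ on an interval }U\quad\Longrightarrow\quad\|(g\eta)|_U\|_k\le C\|\eta\|_m.\tag{2.4}$$

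### 2.2 Stopping times

Put $\Lambda=2C_0$. For an interval $I$ of length $2^{-n}$, let $t(I)$ be the first $t$ with $\max_{2I}(Z_t^{-1})'\ge\Lambda2^n$. Let $\theta_I$ be the law of $Z_{t(I)}$ on the event $\{t(I)<\infty\}$. It is carried by
$$G_I=\{g:\ \Lambda2^n\le\max_{2I}(g^{-1})'\le M\Lambda2^n\}.$$

**Lemma 2.2.** *Every $g\in G_I$ satisfies $g\nu(3I)\ge1/2$. Moreover, $|\theta_I|\le2\nu(3I)$ and $\nu|_{2I}=(\theta_I\nu)|_{2I}$.*

*Proof.* The first claim is Lemma 2.1. The measure $\theta_I\nu$ is the law of $\xi$ on $\{t(I)<\infty\}$. Hence $\theta_I\nu\le\nu$, which gives the second claim.

If $t(I)=\infty$, then $Z_t\nu(J)\le1/2$ for all $t$ and all intervals $J\subset2I$ of length at most $r_0\Lambda^{-1}2^{-n}$. Thus $\xi$ is not interior to $2I$. This gives the third claim. ∎

In particular, each $g$ lies in $G_I$ for at most six $I\in\mathcal D_n$. By (2.4) and Minkowski's inequality, every measure $\theta$ on $G_I$ satisfies
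$$\|(\theta\nu)|_{2I}\|_{n+m}\le C|\theta|\,\|\nu\|_m.\tag{2.5}$$

**Lemma 2.3.** *If an interval $I$ of length $2^{-n}$ is cut into $2^m$ equal intervals $J$, then $\sum_J\nu(3J)^q\le CS_m\,\nu(3I)^q$.*

*Proof.* We may assume $m\ge1$, so that $3J\subset2I$. For $g\in G_I$, the intervals $g^{-1}(3J)$ have length $O(2^{-m})$ and bounded overlap. Apply Lemma 2.2 and Minkowski's inequality. ∎

### 2.3 The functions $\tau(q)$ and $T(q)$

Lemma 2.3 gives $S_{n+m}\le CS_nS_m$, as in the self-conformal case [PS00]. Hence the limit $\tau$ exists, and
$$c\,2^{-\tau m}\le S_m\le2^{-\tau m+o(m)}.\tag{2.6}$$
Since $S_m\le\max_I\nu(I)^{q-1}$, we have $\tau\ge(q-1)\alpha>0$. Lemma 2.3 also shows that, for $j\le m$ and every interval $U$ of length $O(2^{-j})$,
$$\sum_{I\in\mathcal D_m,\ I\cap U\ne\emptyset}\nu(CI)^q\le2^{-\tau m-(q\alpha-\tau)j+o(m)}.\tag{2.7}$$

Fix a compact neighbourhood $K$ of the identity, identified with $[0,1]^3$ by a bi-Lipschitz chart. For $g\in K$ and $I\in\mathcal D_m$, Lemma 2.3 gives $\|(g\nu)|_I\|_{m+k}\le C\|\nu\|_k\,g\nu(CI)$. Integrating in $g$ and summing over $I$ yields
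$$\|\theta\nu\|_{m+k}\le C\|\theta\nu\|_m\|\nu\|_k\qquad\text{for measures }\theta\text{ on }K.\tag{2.8}$$

**Lemma 2.4.** $\tau\le\min\{q-1,T(q),q\alpha\}$.

*Proof.* The first bound is Hölder's inequality. The third follows from $S_m\ge\max_I\nu(I)^q$.

If $2^m\le|g|^2<2^{m+1}$, Lemma 2.1 at $x=\upsilon_+(g)$ gives an $I\in\mathcal D_m$ with $g\nu(I)\ge c$. Since $\nu=\mu^t\nu$, the sum of $\mu^t(\{g\})^q$ over these $g$ is at most $CS_m$. For $0\le s<\tau$ it follows that
$$\sum_g\mu^t(\{g\})^q|g|^{2s}\le C\sum_m2^{sm}S_m<\infty,$$
uniformly in $t$. ∎

## 3 Flattening

In this section we assume that $\tau<q-1$ and $\tau<q\alpha$.

### 3.1 Convolutions

We use the following part of Shmerkin's inverse theorem.

**Theorem 3.1** ([Shm19, Theorem 2.1]). *Given $\beta>0$ and $D_0$, there are $D\ge D_0$ and $\beta'>0$ such that the following holds for all large $m=\ell D$. Let $\eta,\rho$ be probability measures on $2^{-m}\mathbb Z\cap[0,1)$ with $\|\eta*\rho\|_{\ell^q}\ge2^{-\beta'm}\|\eta\|_{\ell^q}$. After translating $\eta$ by a multiple of $2^{-m}$, there are a set $F\subset\operatorname{supp}\eta$ and integers $N_0,\dots,N_{\ell-1}$ such that:*

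1. *$\|\eta|_F\|_{\ell^q}\ge2^{-\beta m}\|\eta\|_{\ell^q}$, and $\eta$ is constant on $F$ up to a factor $2$;*
2. *each dyadic interval of length $2^{-sD}$ meeting $F$ contains exactly $N_s$ dyadic intervals of length $2^{-(s+1)D}$ meeting $F$;*
3. *$D\cdot\#\{s:N_s\ge2^{(1-\beta)D}\}\ge-\log\|\rho\|_{\ell^\infty}-\beta m$.*

**Lemma 3.2.** *For each $\sigma\in(0,1)$ there is $\varepsilon>0$ such that the following holds for large $m$. Let $\rho$ be a measure of mass at most $1$ on an interval of length $2^{-m}$, giving mass at most $2^{-\sigma m}$ to each interval of length $2^{-2m}$. Then for all $I\in\mathcal D_m$,*
$$\|\rho*(\nu|_I)\|_{2m}^q\le2^{-(\tau+\varepsilon)m}\nu(3I)^q.$$

*Proof.* Adding a uniform measure, we may assume that $\rho$ is a probability measure, at the cost of a factor $2$ in the hypothesis. Let $\beta>0$ be small. Choose $D_0\ge2$ such that for $D\ge D_0$ we have $3^q\le2^{\beta D}$ and $CS_D\le2^{-(\tau-\beta)D}$, with $C$ from Lemma 2.3. Take $D,\beta'$ from Theorem 3.1, and put $\varepsilon=\min\{\beta,\beta'\}$ and $\ell=\lfloor m/D\rfloor$.

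Rescale $I$ and the interval carrying $\rho$ to $[0,1/2)$. Let $\eta$ and $\bar\rho$ be the discretisations of $\nu|_I/\nu(3I)$ and $\rho$ at scale $2^{-\ell D}$. Lemma 2.3 gives $\|\eta\|_{\ell^q}^q\le2^{-\tau m+o(m)}$. If the conclusion fails, then
$$\|\eta\|_{\ell^q}^q\ge\|\eta*\bar\rho\|_{\ell^q}^q\ge c\,2^{-(\tau+\varepsilon)m}.$$
So Theorem 3.1 applies, its statement being homogeneous in $\eta$. It gives a set $F$ with
$$\|\eta|_F\|_{\ell^q}^q\ge c\,2^{-(\tau+(q+1)\beta)m},\tag{3.1}$$
and $N_s\ge2^{(1-\beta)D}$ for at least $(\sigma-2\beta)\ell$ values $s\ge1$.

Return to the original coordinate. Choose a first-level interval $J_1$ of the grid which meets $F$; then $3J_1\subset3I$. Given $J_s$, choose $J_{s+1}$ among its $N_s$ children meeting $F$ so as to minimise $\nu(3J_{s+1})$. Lemma 2.3 and the inequality $\sum_{\text{children}}\nu(3J)\le3\nu(3J_s)$ give
$$N_s\,\nu(3J_{s+1})^q\le\min\{2^{-(\tau-\beta)D},\,3^qN_s^{1-q}\}\,\nu(3J_s)^q.$$
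The interval $J_\ell$ corresponds to a point $x\in F$, and $|F|\le CN_1\cdots N_{\ell-1}$. Multiplying over $s$,
$$\|\eta|_F\|_{\ell^q}^q\le2^q|F|\,\eta(x)^q\le C\,2^{-(\tau-\beta)m-(\sigma-2\beta)(q-1-\tau-q\beta)m}.$$
Since $\tau<q-1$, this contradicts (3.1) when $\beta$ is small. ∎

### 3.2 The action of $G$

**Lemma 3.3.** *For each $\sigma\in(0,1)$ there is $\varepsilon>0$ such that the following holds for large $m$. Let $\theta$ be a measure of mass at most $1$, supported within $O(2^{-m})$ of the identity, giving mass at most $2^{-\sigma m}$ to each ball of radius $2^{-2m}$. Then $\|\theta\nu\|_{2m}^q\le2^{-(2\tau+\varepsilon)m}$.*

*Proof.* For $I\in\mathcal D_m$ with centre $y_I$, let $\rho_I$ be the image of $\theta$ under $g\mapsto gy_I-y_I$. It is supported on an interval of length $O(2^{-m})$. For $y\in I$ we have $gy=y+(gy_I-y_I)+O(2^{-2m})$. Hence
$$\|\theta\nu\|_{2m}^q\le C\sum_I\|\rho_I*(\nu|_I)\|_{2m}^q.$$
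Choose $\kappa>0$ with $2\kappa<\sigma/4$ and $3\kappa<(q\alpha-\tau)\sigma/8$. Call $I$ *bad* if $\rho_I$ gives mass greater than $2^{-\kappa m}$ to some interval of length $2^{-2m}$. Split each $\rho_I$ into $O(1)$ pieces. By Lemma 3.2 and (2.6), the intervals which are not bad contribute at most $2^{-(2\tau+c)m}$.

If $I$ is bad, the pairs $(g,h)$ with $d(gy_I,hy_I)\le2^{-2m}$ have $\theta\times\theta$-measure at least $2^{-2\kappa m}$. The pairs with $d_G(g,h)\le2^{-2m+\sigma m/4}$ have measure at most $C2^{-\sigma m/4}$, because $G$ has dimension three.

For any other pair, (2.2) applied to $Q_{g^{-1}h}$ shows that $\{y:d(gy,hy)\le2^{-2m}\}$ is covered by $O(1)$ intervals of length $2^{-\sigma m/8}$. Fubini's theorem and (2.7) now give
$$\sum_{I\text{ bad}}\nu(3I)^q\le C2^{2\kappa m}\,2^{-\tau m-(q\alpha-\tau)\sigma m/8+o(m)}\le2^{-(\tau+\kappa)m}.$$
By Young's inequality and Lemma 2.3, the bad intervals contribute at most $CS_m2^{-(\tau+\kappa)m}$. ∎

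**Proposition 3.4.** *For each $\sigma\in(0,1)$ there is $\varepsilon>0$ such that the following holds for large $m$. Let $n\ge2$, $I\in\mathcal D_n$, and let $\theta$ be a finite measure on $G_I$. There is a set $\mathcal C\subset\{|g|^2\le2^{n+\sigma m}\}$, covered by at most $2^{\sigma m}$ balls of radius $2^{-m}$, such that*
$$\big\|(\theta|_{G\setminus\mathcal C}\,\nu)|_{\frac32I}\big\|_{n+m}\le2^{-\varepsilon m}|\theta|\,\|\nu\|_m.$$

*Proof.* **Step 1: a measure $\theta$ on $K$.** Choose $k$ with $3\cdot2^{-k}\le\sigma/4$. Changing $m$ by a bounded amount, assume that $2^k$ divides $m$, and put $m_j=2^{j-k}m$ for $0\le j\le k$. Call a dyadic cube of side $2^{-m_{j+1}}$ *heavy* if it carries more than a fraction $2^{-\sigma m_j/4}$ of the mass of its parent of side $2^{-m_j}$.

Let $\mathcal C_0$ be the union of the cubes of side $2^{-m}$ whose ancestors at levels $m_1,\dots,m_k$ are all heavy. There are at most $2^{\sigma m/2}$ of these.

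For a cube $B$ of side $2^{-m_j}$, restrict $\theta$ to its children which are not heavy, divide by $\theta(B)$, and translate to the identity. The result satisfies Lemma 3.3 with parameters $m_j$ and $\sigma/5$. Apply (2.8) to pass from scale $2m_j$ to scale $m$, and sum over $B$ and $j$. By (2.6),
$$\|\theta|_{K\setminus\mathcal C_0}\,\nu\|_m\le2^{-cm}|\theta|\,\|\nu\|_m.\tag{3.2}$$

**Step 2: large elements.** Let $g\in G_I$ with $|g|^2>2^{n+\sigma m/4}$. The derivative of $g^{-1}$ at $\upsilon_+(g)$ is $|g|^2$, so $\upsilon_+(g)\notin2I$. By (2.1), $(g^{-1})'\le4\cdot2^{n-\sigma m/4}$ on $\frac32I$. Since $\tau>0$, (2.4) and (2.6) give
$$\|(g\nu)|_{\frac32I}\|_{n+m}\le C\|\nu\|_{m+\lfloor\sigma m/4\rfloor}\le2^{-cm}\|\nu\|_m.$$

**Step 3: the remaining elements.** Let $u$ be a unit vector at the centre of $I$, and let $a\in G$ have columns $2^{n/2}u$ and $2^{-n/2}u^\perp$. If $g\in G_I$ and $|g|^2\le2^{n+\sigma m/4}$, then $|g^{-1}u|\le2^{-n/2}+C2^{-n}|g|$. Hence $|a^{-1}g|^2=|g^{-1}a|^2\le C2^{\sigma m/4}$.

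The set $\{|h|^2\le r\}$ has Haar measure $O(r)$. So the remaining elements are covered by $C2^{\sigma m/4}$ translates $g_iK$ meeting $G_I$, and each $g_i^{-1}$ has derivative $O(2^n)$ on $2I$. Split $\theta$ among these translates, and apply (2.4) and (3.2) to each piece. Take $\mathcal C$ to be the set of remaining elements lying in one of the resulting sets $g_i\mathcal C_0$. ∎

## 4 Transversality

In this section we assume that $\tau<\min\{T(q),q\alpha,q\check\alpha\}$. Put $C_1=4M\Lambda+1$. For $I\in\mathcal D_n$, define
$$\Omega(I)=\{g:\ (g^{-1})'(y)\ge2^n/M\text{ for some }y\in C_1I\}.$$
If $g\in\Omega(I)$, then $|g|^2\ge2^n/M$, and (2.1) places $\upsilon_+(g)$ within $C2^{-n}$ of $I$. So each $g$ lies in $O(1)$ of these sets.

By (2.3), there is a constant $C_2$ such that $\mu^t(\Omega(I))\le w(I):=2\nu(C_2I)$ for all $t$. Put $V=\sum_{I\in\mathcal D_n}w(I)^q$, which is comparable to $S_n$.

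Given intervals $\mathbf I=(I_1,\dots,I_N)$ in $\mathcal D_n$ and lengths $\mathbf t=(t_1,\dots,t_N)$, let $Y_j$ be independent with laws $\mu^{t_j}$. Define
$$W(\mathbf I,\mathbf t)=\sup_B\mathbf P\big(Y_j\in\Omega(I_j)\text{ for all }j,\ \ Y_1\cdots Y_N\in B\big),$$
where $B$ ranges over balls of radius $2^{-LnN}$, with $L$ as below.

**Proposition 4.1.** *Let $A\ge1$ and $L=\lceil A\log M\rceil+2$. There is $\kappa=\kappa(\mu,q)>0$ such that, for all large $n$, all even $N\ge N(n)$, and all $\mathbf t$ with $\sum t_j\le AnN$,*
$$\sum_{\mathbf I}W(\mathbf I,\mathbf t)^{q-1}\prod_jw(I_j)\le V^N2^{-\kappa nN}.$$

### 4.1 One block

A *block of length $t$* is sampled as follows. Choose $I\in\mathcal D_n$ with probability $w(I)^q/V$. Then choose $g$ with the sub-probability law $\mu^t|_{\Omega(I)}/w(I)$, assigning the missing mass to a cemetery state. Events involving $g$ are understood to exclude that state. Let $g'$ be a second sample, conditionally independent of $g$ given $I$.

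Fix $a\in(0,1/3)$ with $(1-3a)\check\alpha>\tau/q$.

**Lemma 4.2.** *For large $n$, the following bounds hold uniformly in $t$ and in the interval $U$:*

1. *$\mathbf P(\upsilon_+(g)\in U)\le2^{-cn}$ if $|U|\le2^{-an}$;*
2. *$\mathbf P(\omega_-(g)\in U)\le2^{-cn}$ if $|U|\le2^{-(1-3a)n}$;*
3. *$\mathbf P(g'=\pm g)\le2^{-cn}$.*

*Proof.* The first event forces $I$ to lie within $C2^{-n}$ of $U$. By (2.7), its probability is at most $2^{-(q\alpha-\tau)an+o(n)}$.

For the second, note that $|g\omega_-(g)|^2=|g|^{-2}\le M2^{-n}$. By (2.3), the elements of $\bigcup_I\Omega(I)$ with $\omega_-(g)\in U$ have $\mu^t$-measure at most $2^{-(1-3a)\check\alpha n+o(n)}$. Each is weighted by at most $C\max_Iw(I)^{q-1}/V\le CV^{-1/q}\le C2^{\tau n/q}$. The choice of $a$ gives the bound.

For the third, fix $s\in(\tau,T(q))$, and let $p_I$ be the mass of the largest atom of $\mu^t$ in $\Omega(I)$. The definition of $T(q)$ gives $\sum_Ip_I^q\le C2^{-sn}$. By Hölder's inequality, the probability is at most
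$$\frac2V\sum_Iw(I)^{q-1}p_I\le2V^{-1/q}\Big(\sum_Ip_I^q\Big)^{1/q}\le C2^{-(s-\tau)n/q}.\qquad∎$$

### 4.2 Proof of Proposition 4.1

Sample independent blocks of lengths $t_1,\dots,t_N$. For odd $j$ take two samples $g_j,g_j'$, and for even $j$ take one sample $h_j$. Put
$$Z=g_1h_2g_3h_4\cdots h_N,\qquad Z'=g_1'h_2g_3'h_4\cdots h_N.$$
Let $\mathsf F$ be the event that $d_G(Z,Z')\le2^{1-LnN}$.

Given $\mathbf I$ and the $h_j$, the products $Z$ and $Z'$ are independent with the same law. By Cauchy–Schwarz,
$$\Big(W(\mathbf I,\mathbf t)\Big/\prod_jw(I_j)\Big)^2\le\mathbf P(\mathsf F\mid\mathbf I).$$
By Jensen's inequality, the sum in the proposition is at most $V^N\mathbf P(\mathsf F)^{\min\{q-1,2\}/2}$. It therefore suffices to prove $\mathbf P(\mathsf F)\le2^{-cnN}$.

**The discrepancy.** Define matrices $\gamma_j$ by $\gamma_0=\mathrm{Id}$ and
$$\gamma_j=g_j^{-1}\gamma_{j-1}g_j'\quad(j\text{ odd}),\qquad\gamma_j=h_j^{-1}\gamma_{j-1}h_j\quad(j\text{ even}).$$
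Then $\gamma_N=Z^{-1}Z'$. Let $\beta_j$ solve the same recursion with terminal condition $\beta_N=\mathrm{Id}$. Thus $\gamma_j$ depends only on blocks $1,\dots,j$, while $\beta_j$ depends only on blocks $j+1,\dots,N$. On $\mathsf F$,
$$|\gamma_j-\beta_j|\le M^{AnN}|\gamma_N-\mathrm{Id}|\le2^{-nN}\qquad\text{for all }j.\tag{4.1}$$

**Odd blocks.** Call an odd index $j$ *short* if $t_j\le20An$. At least $9N/20$ odd indices are short. Only finitely many lengths are involved, so Lemma 4.2(3) provides $\rho=\rho(n)>0$ such that, for each short $j$, the event
$$\mathsf C_j=\Big\{\min_\pm|g_j^{-1}g_j'\mp\mathrm{Id}|<\rho\Big\}$$
has probability at most $2^{1-cn}$.

An element $\gamma\in G$ with $\|Q_\gamma\|$ small is close to $\pm\mathrm{Id}$, and short blocks range over a compact set. Hence there is $\rho'=\rho'(n)>0$ such that
$$j\text{ short and }\mathsf C_j\text{ fails}\quad\Longrightarrow\quad\max\{\|Q_{\gamma_{j-1}}\|,\|Q_{\gamma_j}\|\}\ge\rho'.\tag{4.2}$$
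We need no lower bound on $\rho'$, because $N$ is chosen afterwards.

**Even blocks.** For a quadratic form $Q$, let $z(Q)\in\mathbb P$ be an eigendirection for its eigenvalue of smaller modulus, chosen measurably. For even $i$, define
$$\begin{aligned}\mathsf A_i&=\big\{|Q_{\gamma_{i-1}}(\upsilon_+(h_i))|<2^{-2an}\|Q_{\gamma_{i-1}}\|\big\},\\ \mathsf B_i&=\big\{d(\omega_-(h_i),z(Q_{\beta_i}))\le\tfrac12\,2^{-(1-3a)n}\big\}.\end{aligned}$$
By (2.2) and Lemma 4.2(1), $\mathsf A_i$ has conditional probability at most $C2^{-cn}$ given the *earlier* blocks. By Lemma 4.2(2), $\mathsf B_i$ has conditional probability at most $2^{-cn}$ given the *later* blocks.

We claim that on $\mathsf F$,
$$\max\{\|Q_{\gamma_{i-1}}\|,\|Q_{\gamma_i}\|\}\ge\rho'\quad\Longrightarrow\quad\mathsf A_i\text{ or }\mathsf B_i\text{ holds}.\tag{4.3}$$
Write $Q=Q_{\gamma_{i-1}}$ and $h=h_i$, so that $Q_{\gamma_i}=Q\circ h$ and $Q\ne0$. Let $u$ be a unit vector orthogonal to $\omega_-(h)$. The singular value decomposition of $h$ gives
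$$Q\circ h=|h|^2\,Q(\upsilon_+(h))\,\langle\cdot,u\rangle^2+O(\|Q\|).$$
Suppose that $\mathsf A_i$ fails. The first term then has norm at least $M^{-1}2^{(1-2a)n}\|Q\|$. So $\|Q_{\gamma_i}\|\ge\|Q\|$, and hence $\|Q_{\gamma_i}\|\ge\rho'$. Moreover, $Q_{\gamma_i}/\|Q_{\gamma_i}\|$ is within $C2^{-(1-2a)n}$ of $\pm\langle\cdot,u\rangle^2$.

If $N$ is so large that $2^{-nN}\le2^{-n}\rho'$, then (4.1) shows that the same holds for $Q_{\beta_i}/\|Q_{\beta_i}\|$. Thus $z(Q_{\beta_i})$ is within $C2^{-(1-2a)n}$ of $\omega_-(h)$, and $\mathsf B_i$ holds. This proves (4.3).

**Counting.** By (4.2) and (4.3), on $\mathsf F$ each short index $j$ forces one of $\mathsf C_j$, $\mathsf A_{j\pm1}$, $\mathsf B_{j\pm1}$. (For $j=1$, use $Q_{\gamma_0}=0$.) Each even index is used at most twice. Therefore one of the three families contains at least $N/12$ events which occur.

Fix the family and the set of indices. Expose the blocks from left to right for the $\mathsf A_i$, from right to left for the $\mathsf B_i$, and use independence for the $\mathsf C_j$. This gives
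$$\mathbf P(\mathsf F)\le3\cdot2^N(C2^{-cn})^{N/12}\le2^{-cnN/13}$$
for large $n$. ∎

## 5 Concluding the proof of the main theorems

### 5.1 Proof of Theorem 1.1

The upper bound is Lemma 2.4. Suppose, for a contradiction, that
$$\tau<\min\{q-1,T(q),q\alpha,q\check\alpha\}.$$
By the large deviation bound of §2.1, there is an integer $A=A(\mu)$ such that, for large $R$,
$$\mathbf P(|Z_t|\le2^R\text{ for some }t>AR)\le2^{-2R}.\tag{5.1}$$
Take $L$ and $\kappa$ from Proposition 4.1. We choose a small $\sigma>0$, then a large $n$, and finally let $N\to\infty$ through even integers. Put $R=nN$ and $m=LR$. Let $\varepsilon$ correspond to $\sigma$ in Proposition 3.4.

**Step 1: flattening at every scale.** For $J\in\mathcal D_{jn}$, let $J_1\supset\dots\supset J_j=J$ be its ancestors, with $J_i\in\mathcal D_{in}$. Their stopping times satisfy $t(J_1)\le\dots\le t(J_j)$.

We define recursively a partition of $\{t(J)<\infty\}$ into events $\mathsf E(J,b)$, $b\in\{0,1\}^j$, each determined by the walk up to time $t(J)$. For $b\in\{0,1\}^{j-1}$, let $\theta_{J,b}$ be the law of $Z_{t(J)}$ on
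$$\mathsf E(J_{j-1},b)\cap\{t(J)<\infty\},$$
omitting the first condition if $j=1$. Apply Proposition 3.4 to $\theta_{J,b}$ with precision $2^{-n}$, obtaining a set $\mathcal C(J,b)$. Let $\mathsf E(J,b1)$ be the part of this event on which $Z_{t(J)}\in\mathcal C(J,b)$, and let $\mathsf E(J,b0)$ be the rest.

Let $e\in\{0,1\}$, and let $\theta^e$ be the law of $Z_{t(J)}$ on $\mathsf E(J,be)$. The law of $\xi$ on that event is $\theta^e\nu$. For $J'\in\mathcal D_{(j+1)n}$ inside $J$, Lemma 2.2 and the strong Markov property give $|\theta_{J',be}|\le2\,\theta^e\nu(3J')$. Also $3J'\subset\frac32J$. By (2.5) and Proposition 3.4,
$$\sum_{J'\subset J}|\theta_{J',be}|^q\le CS_n\,2^{-q\varepsilon n(1-e)}\,|\theta_{J,b}|^q.$$
Iterating, if $b\in\{0,1\}^{N-1}$ has $z$ zeros, then
$$\sum_{J\in\mathcal D_R}|\theta_{J,b}|^q\le(CS_n)^N2^{-q\varepsilon nz}.\tag{5.2}$$
Call $b$ *good* if $z\le\sigma N$.

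**Step 2: flattening at the last scale.** For $J\in\mathcal D_R$, Lemma 2.2 gives $\nu|_J=\sum_b(\theta_{J,b}\nu)|_J$. Apply Proposition 3.4 to each $\theta_{J,b}$ with parameter $\sigma/L$ and precision $2^{-m}$. This gives $\varepsilon'>0$ and sets $\mathcal C^*(J,b)\subset\{|g|\le2^R\}$, each covered by at most $2^{\sigma R}$ balls of radius $2^{-m}$.

Let $\mathsf G_J$ be the event that $t(J)\le AR$ and that, for some good $b$, the event $\mathsf E(J_{N-1},b)$ holds and $Z_{t(J)}\in\mathcal C^*(J,b)$. Minkowski's inequality and (2.5) give
$$\frac{\|\nu\|_{R+m}}{C\|\nu\|_m}\le\Big(\sum_J\mathbf P(\mathsf G_J)^q\Big)^{1/q}+2^N(CS_n)^{N/q}2^{-\varepsilon\sigma R}+2^{-\varepsilon'm}\|\nu\|_R+2^{R/q-2R}.$$
The last three terms account, in order, for the words $b$ which are not good, by (5.2); for elements outside $\mathcal C^*(J,b)$; and for times $t(J)>AR$, by (5.1).

For large $n$, all three are exponentially smaller than $2^{-\tau R/q}$. By (2.6), the left side is $2^{-\tau R/q+o(R)}$. Hence
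$$\sum_{J\in\mathcal D_R}\mathbf P(\mathsf G_J)^q\ge2^{-\tau R-o(R)}.\tag{5.3}$$

**Step 3: reduction to independent blocks.** Fix $J\in\mathcal D_R$, with centre $x_J$, and put $t(J_0)=0$. On $\mathsf G_J$, define
$$t_j=t(J_j)-t(J_{j-1}),\qquad Y_j=Z_{t(J_{j-1})}^{-1}Z_{t(J_j)},$$
and let $I_j\in\mathcal D_n$ be the interval containing $Z_{t(J_{j-1})}^{-1}x_J$. We call $(\mathbf I,\mathbf t)$ the *label* of the trajectory.

At some $x\in2J_j$, the derivative of $Z_{t(J_j)}^{-1}$ is at least $\Lambda2^{jn}$. On $2J_j$, the derivative of $Z_{t(J_{j-1})}^{-1}$ is at most $M\Lambda2^{(j-1)n}$. So the point $y=Z_{t(J_{j-1})}^{-1}x$ lies in $C_1I_j$ and satisfies $(Y_j^{-1})'(y)\ge2^n/M$. That is,
$$Y_j\in\Omega(I_j)\qquad\text{for all }j.$$

Few labels are possible for a given $J$. Fix a good $b$. The interval $I_1$ is determined by $J$. If $b_{j-1}=1$, then $Z_{t(J_{j-1})}$ lies in one of $2^{\sigma n}$ prescribed balls of radius $2^{-n}$, which leaves at most $C2^{\sigma n}$ choices for $I_j$. Otherwise there are at most $2^n$ choices. The number of vectors $\mathbf t$ is at most $\binom{AR+N}{N}\le(CAn)^N$. Summing over $b$, there are at most $2^{3\sigma R}$ possible labels when $n$ is large.

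Let $P_J(\mathbf I,\mathbf t)$ be the probability that $\mathsf G_J$ occurs with label $(\mathbf I,\mathbf t)$. For fixed $\mathbf t$, the $Y_j$ agree on this event with independent increments over deterministic time intervals. Therefore
$$P_J(\mathbf I,\mathbf t)\le2^{N+\sigma R}\,W(\mathbf I,\mathbf t),\qquad\sum_JP_J(\mathbf I,\mathbf t)\le6\prod_jw(I_j).$$
The second inequality holds because $Y_1\cdots Y_N$ belongs to $G_J$ for at most six $J$.

By Hölder's inequality and Proposition 4.1,
$$\begin{aligned}\sum_J\mathbf P(\mathsf G_J)^q&\le2^{3\sigma(q-1)R}\sum_{\mathbf t,\mathbf I}\sum_JP_J(\mathbf I,\mathbf t)^q\\&\le2^{C\sigma R}\sum_{\mathbf t}\sum_{\mathbf I}W(\mathbf I,\mathbf t)^{q-1}\prod_jw(I_j)\\&\le2^{C\sigma R}(CAn)^NV^N2^{-\kappa R}\ \le\ 2^{(-\tau+C'\sigma-\kappa)R}\end{aligned}$$
for large $n$. The constants $C'$ and $\kappa$ do not depend on $\sigma$. For $\sigma<\kappa/C'$ this contradicts (5.3). ∎

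*Proof of Corollary 1.2.* For $q<q_0$ we have $q-1<q\min\{\alpha,\check\alpha\}$, so Theorem 1.1 gives the formula. If $\mu$ has no atoms, then neither does $\mu^n$ for $n\ge1$, so $T(q)=\infty$. Finally, Hausdorff dimension is at least $L^q$ dimension for $q>1$. ∎

### 5.2 Proof of Theorem 1.3

The argument combines Lemma 2.3, in the manner of [Fen07], with Patterson's construction of conformal measures. Put $a=\tau'(q)$, and let $I_n(x)$ be the interval of $\mathcal D_n$ containing $x$.

If $\nu$ has local dimension $a$ at $x$, then $\nu(3I_n(x))\ge2^{-(a+\varepsilon)n}$ for all large $n$. At most $CS_n2^{q(a+\varepsilon)n}$ intervals of $\mathcal D_n$ satisfy this inequality. This proves the upper bound.

For $s<\tau$, let $\eta_s$ be the normalisation of $\sum_m2^{sm}\sum_{J\in\mathcal D_m}\nu(J)^q\delta_{x_J}$, where $x_J$ is the centre of $J$. By (2.6), the normalising sum diverges as $s\uparrow\tau$. Lemma 2.3 then shows that any weak limit $\eta$ satisfies
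$$\eta(I)\le C2^{\tau n}\nu(5I)^q\qquad(I\in\mathcal D_n).\tag{5.4}$$
For small $h>0$, it follows that
$$\eta\{x:\nu(5I_n(x))\ge2^{-(a-\varepsilon)n}\}\le2^{(\tau(q)-\tau(q+h)+h(a-\varepsilon))n+o(n)}.$$
This is summable in $n$, by differentiability. The same argument with $q-h$ treats the event $\nu(5I_n(x))\le2^{-(a+\varepsilon)n}$.

By Borel–Cantelli, $\nu$ has local dimension $a$ at $\eta$-almost every point. At these points (5.4) gives $\eta(I_n(x))\le2^{-(qa-\tau)n+o(n)}$. The mass distribution principle gives the lower bound. ∎

### 5.3 Proof of Theorem 1.4

Take $q=2$. Let $\mu_E$ be the law of
$$g_E(v)=\begin{pmatrix}E-\lambda v&-1\\1&0\end{pmatrix},\qquad v=\pm1.$$
It is SIP for $\lambda\ne0$. Exchanging the two coordinates conjugates $g_E(v)$ to its inverse, so $\check\nu_E$ is a reflection of $\nu_E$.

Let $\mathcal I=\{\delta/2\le|E|\le2-\delta/2\}$, and fix $\lambda>0$ small enough for Lemmas A.1 and A.2. Constants below may depend on $\lambda$ and $\delta$. Those lemmas give $\dim_F\nu_E\ge1/2$ and $T(2)\ge1$ for $E\in\mathcal I$. By Theorem 1.1, $\tau(2)=1$ for every $E\in\mathcal I$.

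The measures $\nu_E$ have no atoms and, by uniqueness, vary weakly continuously. So each $S_m$ is continuous in $E$, and $r_0$ can be chosen uniformly on $\mathcal I$. The constant in $S_{n+m}\le CS_nS_m$ is therefore uniform too. By compactness, for each $\varepsilon>0$ we have $S_m\le C_\varepsilon2^{-(1-\varepsilon)m}$ throughout $\mathcal I$. Equivalently,
$$\big\|x\mapsto\nu_E(B(x,r))\big\|_{L^2}\le C_\varepsilon r^{1-\varepsilon/2},\tag{5.5}$$
and the same holds for $\check\nu_E$.

Let $P_Ef(x)=\int f(gx)\,d\mu_E(g)$ and $\varphi_E(x)=\int\log|gx|\,d\mu_E(g)$. Furstenberg's formula says that the Lyapunov exponent is $\chi(E)=\nu_E(\varphi_E)$. Put $f_t=P_E^t\varphi_E$. By (2.3),
$$|f_t'(x)|\le C\int|gx|^{-2}\,d\mu_E^t(g)\le C+C\sum_{0\le j\le Ct}2^j\,\check\nu_E(B(x,C_02^{-j})).$$
Thus (5.5) gives $\|f_t'\|_{L^2}\le C_\varepsilon2^{C\varepsilon t}$.

Let $E,E'\in\mathcal I$ with $|E-E'|\le2^{-m}$. By Lemma A.1, there is $n\le Cm$ with $\|f_n-\chi(E)\|_\infty\le C2^{-m}$. Telescoping, and using the stationarity of $\nu_{E'}$,
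$$|\chi(E)-\chi(E')|\le C2^{-m}+\sum_{t<n}\big|\nu_{E'}((P_E-P_{E'})f_t)\big|.$$
The points $g_E(v)y$ and $g_{E'}(v)y$ are at distance at most $C2^{-m}$. Using stationarity again, each summand is at most
$$\int|f_t'(x)|\,\nu_{E'}(B(x,C2^{-m}))\,dx\le C_\varepsilon2^{-m+C\varepsilon m}.$$
Since $\varepsilon$ is arbitrary, $\chi$ is Hölder continuous of every exponent less than one on $\mathcal I$.

By the Thouless formula [CS83], $\chi$ and the integrated density of states are, up to normalisation, conjugate harmonic boundary values. Privalov's theorem transfers each Hölder exponent less than one to compact subsets of the interior of $\mathcal I$. ∎

## Appendix A. Weak-disorder estimates

We keep the notation of §5.3. Write $E=2\cos k$. We have $g_E(v)=g_E(0)(\mathrm{Id}+\lambda v\,e_2e_1^{\mathsf T})$. After a conjugation bounded uniformly on $\mathcal I$, this becomes
$$g=\mathcal R\,(\mathrm{Id}+\lambda va\,e_2e_1^{\mathsf T}),\tag{A.1}$$
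where $\mathcal R$ is the rotation by $\pm k$, and $|a|$ is bounded above and below in terms of $\delta$.

**Lemma A.1.** *For small $\lambda>0$ there is $b>0$ such that, for all $E\in\mathcal I$, all $t$ and all $x,y$,*
$$\int d(gx,gy)^{1/2}\,d\mu_E^t(g)\le C2^{-bt}d(x,y)^{1/2}.$$
*Moreover, $\dim_F\nu_E\ge1/2$.*

*Proof.* We use the Figotin–Pastur expansion [PF92]. In the coordinates (A.1), if $x$ has angle $\vartheta$, then
$$\mathbf E|gx|^{-1}=1+\lambda^2a^2f(\vartheta)+O(\lambda^3),\qquad f(\vartheta)=-\tfrac12\cos^2\vartheta+\tfrac32\sin^2\vartheta\cos^2\vartheta.$$
The function $f$ has mean $-1/16$, and its other frequencies are $\pm2$ and $\pm4$. On $\mathcal I$, both $e^{2ik}$ and $e^{4ik}$ stay away from $1$. So there is a trigonometric polynomial $\psi$, bounded in terms of $\delta$, with $\psi(\vartheta\pm k)-\psi(\vartheta)=-f(\vartheta)-1/16$.

The function $\phi=1+\lambda^2a^2\psi$ then satisfies
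$$\mathbf E\big[|gx|^{-1}\phi(gx)\big]\le(1-\lambda^2a^2/32)\,\phi(x)$$
for small $\lambda$. Hence $\sup_x\int|gx|^{-1}d\mu_E^t\le C2^{-bt}$. The first claim follows from (2.1) and Cauchy–Schwarz.

Let $I=[x,y]$ be a short interval, and put $r_1=\min\{r_0,1/(2M)\}$. If the limit point of the walk $X_1^{-1}\cdots X_t^{-1}$ is interior to $I$, then $\check\nu_E(X_t\cdots X_1I)\to1$. So there is a first time at which $X_t\cdots X_1I$ has length at least $r_1$. At that time its length is at most $1/2$, so its endpoints are at least $r_1$ apart. Markov's inequality and the first claim give
$$\check\nu_E(I)\le C\sum_t2^{-bt}|I|^{1/2}.$$
The same bound holds for the reflected measure $\nu_E$. ∎

**Lemma A.2.** *For small $\lambda>0$ and $E\in\mathcal I$, we have $T(2)\ge1$.*

*Proof.* Breuillard's uniform Tits alternative [Bre11] provides an absolute $n_0$ with the following property. If a finite symmetric set $F\subset\mathrm{SL}(2,\mathbb C)$ contains the identity and generates a group which is not virtually solvable, then $F^{n_0}$ contains two free generators.

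Apply this to the support of $\check\mu_E^2*\mu_E^2$, whose atoms have mass at least $1/16$. With $g_\pm=g_E(\pm1)$, this support contains $u=g_+^{-1}g_-$ and $g_+^{-1}ug_+$. These are nontrivial unipotents with different fixed points, so the hypothesis holds.

Kesten's bound for the free group now shows that convolution by $\mu_E^2$ on $\ell^2$ of the generated group has norm at most an absolute constant less than one. Hence
$$\sum_g\mu_E^t(\{g\})^2\le C2^{-c_0t},$$
where $c_0>0$ is absolute. By (A.1), $|g|\le C(1+C\lambda)^t$ on the support of $\mu_E^t$, with $C$ depending only on $\delta$. So $\sum_g\mu_E^t(\{g\})^2|g|^2$ is bounded when $\lambda$ is small. ∎
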